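# A gap theorem for residual finiteness growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deré, Matthys and Vandeputte proved that finitely generated virtually nilpotent groups have residual finiteness growth $\log^\delta n$. We prove the conjectured converse under a much weaker hypothesis: a finitely generated group with residual finiteness growth $o(n/\log n)$ is virtually nilpotent. The exponent $1$ is optimal, since we show that $\mathbb Z\wr\mathbb Z$ has growth $O(n\log n)$. We also prove the Tits alternative for groups with polynomially bounded residual finiteness growth, and a power lower bound at every scale for groups that are not virtually nilpotent.

## 1. Introduction

Let $G$ be a finitely generated residually finite group. Following Bou-Rabee [2], let $\mathrm{RF}_G(n)$ be the least $m$ such that every nontrivial element of word length at most $n$ survives in a quotient of order at most $m$. Write $f\preceq g$ if $f(n)\le Cg(Cn)$ for some $C$ and all large $n$, and $f\approx g$ if $f\preceq g\preceq f$. Finitely generated subgroups $H\le G$ satisfy $\mathrm{RF}_H\preceq \mathrm{RF}_G$.

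### Previous results

Deré, Matthys and Vandeputte [10, Theorem A] proved that if $G$ is virtually nilpotent, then $\mathrm{RF}_G\approx\log^\delta$ for an integer $\delta\ge0$. This is one implication of a conjecture of Deré and Matthys [8, Conjecture 1]. The converse was known in special cases.

- Bou-Rabee and McReynolds [4] proved it for linear groups.
- Deré and Matthys [9, Theorem C] proved $n\preceq\mathrm{RF}_G$ for virtually solvable minimax groups that are not virtually nilpotent.
- By Lubotzky's bound on normal subgroup growth [16], polylogarithmic $\mathrm{RF}_G$ forces word growth at most $\exp(n^{o(1)})$. So the converse holds wherever Grigorchuk's gap conjecture does. Eberhard, Maini, Sabatini and Tracey [11] prove that conjecture for residually finite groups conditionally on Babai's diameter conjecture.

### New results

In the following theorems, $G$ is any finitely generated residually finite group and $W=\mathbb Z\wr\mathbb Z$.

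**Theorem A (the gap).**

1. $n/\log n\preceq \mathrm{RF}_W\preceq n\log n$.
2. If $\mathrm{RF}_G$ is polynomially bounded, then either $G$ is virtually nilpotent or $\mathrm{RF}_W\preceq\mathrm{RF}_G$.
3. The following are equivalent:
   - $G$ is virtually nilpotent;
   - $\mathrm{RF}_G\approx\log^\delta$ for an integer $\delta\ge0$;
   - $\mathrm{RF}_G(n)=o(n/\log n)$.

Part 3 completes the proof of the Deré–Matthys conjecture. Parts 1 and 2 identify the other end of the gap: every residual finiteness growth type strictly below $\mathrm{RF}_W$ is a power of $\log$.

**Theorem B (Tits alternative).** If $\mathrm{RF}_G$ is polynomially bounded, then $G$ is virtually solvable or contains a nonabelian free subgroup.

Finitely generated linear groups satisfy this hypothesis [5]. So Theorem B extends the theorem of Tits, which is used in its proof.

**Theorem C (every scale).** There is an absolute constant $c>0$ such that, if $G$ is generated by $d$ elements and is not virtually nilpotent, then $n^{c/d}\preceq\mathrm{RF}_G$.

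Thus $G$ is virtually nilpotent as soon as $\mathrm{RF}_G(n)\le n^{o(1)}$ along some sequence $n\to\infty$.

We do not determine $\mathrm{RF}_W$ more precisely than in Theorem A, nor whether the exponent in Theorem C can be made independent of $d$. The proofs rely on the classification of finite simple groups.

Three known devices are used. The first is Milnor's argument for finite generation of normal closures [17], whose finite form appears in [11, §3]. The second is the use of balanced commutators as common multiples, as in [4, 7]. The third is the cube argument of Babai and Szemerédi [1].

## 2. Tools

Fix a finite symmetric generating set $S$ of $G$, with word length $|g|$ and balls $B(r)$. Logarithms are to base $2$. We write $x^g=g^{-1}xg$ and $[x,y]=x^{-1}x^y$. For a finite group $P$, let $e(P)$ be the largest order of an element.

Call a finite group *prime* if it has a unique minimal normal subgroup (its socle) and that subgroup is nonabelian. In a prime group, any two nontrivial normal subgroups have nontrivial commutator. If $U/V$ is a nonabelian chief factor of a finite group $Q$, then $Q/C_Q(U/V)$ is prime, and its socle is the image of $U$. Consequently, **a normal subgroup of $Q$ that dies in every prime quotient of $Q$ is solvable.**

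### Quoted results

**(F1)** A solvable group of order at most $m$ has derived length at most $\mathrm{dl}(m):=\lceil 3\log\log m+9\rceil$ (Glasby [12]).

**(F2)** Every Cayley graph of a finite group $P$ has diameter at most $e(P)|P|^{o(1)}$.

Indeed, [11, Theorem 1.1] implies
$$\operatorname{diam}P\ll e(P)(\log|P|)^{31+5\theta}\max_T\{1,\operatorname{diam}T\}.$$
Here $T$ ranges over the nonabelian composition factors, $\theta=\max_T\{1,\log\operatorname{diam}T/\log\mu(T)\}$, and $\mu(T)$ is the minimal permutation degree. The bounds of Helfgott–Seress, Halasi–Maróti–Pyber–Qiao, Breuillard–Green–Tao and Pyber–Szabó, recalled in [11, §1], give $\theta=O((\log\log|P|)^4)$ and $\operatorname{diam}T=|T|^{o(1)}$.

**(F3)** There are at most $n^{O(d)}$ conjugacy classes of $d$-generated primitive subgroups of $\mathrm{Sym}(n)$, with an absolute implied constant (Jaikin-Zapirain and Pyber [15]).

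**(F4)** A nonabelian free group $F$ satisfies $n^{3/2-\varepsilon}\preceq\mathrm{RF}_F$ for every $\varepsilon>0$ (Bradford and Thom [7]).

**(F5)** Finite groups with a bounded number of generators and bounded exponent have bounded order (the restricted Burnside problem, completed by Zelmanov [19]).

### Weights of normal subgroups

Let $w\ge1$. Say that $N\trianglelefteq G$ has *weight at most $w$* if, for every finite quotient $\pi:G\to Q$, the group $\pi(N)$ is generated by $\pi(N\cap B(w\log|Q|))$.

**Lemma 2.1.**

(a) The normal closure of a subset of $B(\ell)$ has weight at most $\ell+2$.

(b) If $M$ and $N$ have weight at most $w$, then $[M,N]$ has weight at most $6w$.

If $\mathrm{RF}_G$ is polynomially bounded, then moreover:

(c) There is $C$ such that every nontrivial normal subgroup of weight at most $w$ has nontrivial image in a quotient of order at most $(2w)^C$.

(d) If $N$ has finite weight, then $G/C_G(N)$ is residually finite and $\mathrm{RF}_{G/C_G(N)}\preceq\mathrm{RF}_G$.

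*Proof.* For $X\subseteq G$, consider the increasing subgroups $Q_r=\langle\pi(x^g):x\in X,\ |g|\le r\rangle$ of $Q$. Each strict increase at least doubles the order, so $Q_r=Q_{r+1}$ for some $r\le\log|Q|$. This $Q_r$ is normal, so it is the normal closure of $\pi(X)$. This proves (a).

For (b), take $X$ to consist of the commutators $[x,y]$ with $x\in M$ and $y\in N$ of length at most $w\log|Q|$. The resulting weight is at most $4w+2\le6w$.

Now suppose $\mathrm{RF}_G(n)\le(2n)^{C_0}$ for all $n\ge1$.

For (c), let $x$ be a shortest nontrivial element of the subgroup. It survives in some $Q$ with $|Q|\le(2|x|)^{C_0}$. Minimality and the definition of weight give
$$|x|\le w\log|Q|\le C_0w\log(2|x|).$$
Hence $|x|=O(w^2)$, and (c) follows.

For (d), let $N$ have weight at most $w$ and let $g\in B(n)\setminus C_G(N)$. Choose a shortest $x\in N$ with $[g,x]\ne1$. This commutator survives under some $\pi:G\to Q$ with $|Q|\le\mathrm{RF}_G(2n+2|x|)$. Since $\pi(g)$ does not centralize $\pi(N)$, minimality gives
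$$|x|\le w\log|Q|\le C_0w\log(4n+4|x|).$$
So $|x|=O(n)$. Finally, $g$ survives in $Q/C_Q(\pi(N))$, which is a quotient of $G/C_G(N)$. ∎

## 3. The Tits alternative

We first show that, in the absence of free subgroups, prime quotients have only elements of small order.

**Lemma 3.1.** Let $H$ be finitely generated with no nonabelian free subgroup, and fix $n$. There is $k$ such that every image of $H$ in $\mathrm{GL}_n(\Omega)$, for every algebraically closed field $\Omega$, has a triangularizable normal subgroup of index at most $k$.

*Proof.* Let $H(i)$ be the intersection of the subgroups of index at most $i$. It is normal, of finite index and finitely generated. If the lemma fails, there are representations $\rho_i$ of degree $n$ with $\rho_i(H(i))$ not triangularizable.

Let $\rho$ be a nonprincipal ultraproduct of the $\rho_i$. By Tits' theorem [18], $\rho(H)$ is virtually solvable. By the Lie–Kolchin–Mal'cev theorem, some $\rho(H(j))$ is triangularizable. Since $H(j)$ is finitely generated, $\rho_i(H(j))$ is triangularizable for some $i\ge j$. This is a contradiction. ∎

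The next lemma deals with field automorphisms.

**Lemma 3.2.** Fix $H$ and $n$ as above. Let $\Omega=\overline{\mathbb F}_p$, and let $T\le\mathrm{GL}_n(\Omega)$ be a finite nonabelian simple group invariant under the entrywise Frobenius map $\sigma$. Suppose that a homomorphism $\varphi:H\to\operatorname{Aut}T$ satisfies
$$\operatorname{Inn}T\le\varphi(H)\le\langle\operatorname{Inn}T,\sigma\rangle .$$
Then $|T|$ is bounded in terms of $H$ and $n$ only.

*Proof.* Identify $T$ with $\operatorname{Inn}T$, so that $\varphi(H')=T$. Fix a finite symmetric generating set of $H$. For each generator $s$, extend $\varphi(s)$ to a semilinear ring automorphism $\tilde s$ of $M_n(\Omega)$, namely a conjugation composed with a power of $\sigma$.

Let $H_r$ be generated by the elements $[s,s']^g$, where $s,s'$ are generators and $|g|\le r$. Put $T_r=\varphi(H_r)$. These groups increase to $T$, and $\tilde s(T_r)\subseteq T_{r+1}$. For any subfield $F\subseteq\Omega$ we have:

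$(*)$ If $T_r$ and $T_{r+1}$ have the same $F$-span, then this span contains $T$.

Indeed, the span is then a ring preserved by every $\tilde s$. The same reasoning applies to the image of $T$ in any $\Omega$-algebra on which the maps $\tilde s$ induce compatible semilinear automorphisms.

Take $r=n^4$ and $F=\Omega$. Apply $(*)$ and a dimension count, both in $M_n(\Omega)$ and to the conjugation representation in $\operatorname{End}_\Omega(M_n(\Omega))$. We obtain:

- $T_r$ and $T$ span the same subalgebra $A$ of $M_n(\Omega)$;
- every subspace of $M_n(\Omega)$ invariant under conjugation by $T_r$ is invariant under conjugation by $T$.

The finitely generated group $H_{r+1}$ does not depend on $T$. By Lemma 3.1, $T_{r+1}$ has a triangularizable normal subgroup $U$ of index at most $k=k(H,n)$. The span of $U$ is invariant under $T_r$, hence under $T$. Its intersection with $T$ is a triangularizable normal subgroup of $T$, so it is trivial. Thus $U=1$ and $|T_{r+1}|\le k$.

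The algebra $\bar A=A/\operatorname{rad}A$ is a product of matrix algebras. The group $T$ embeds in $\bar A^\times$, because $1+\operatorname{rad}A$ is a nilpotent group. Let $\tau$ be the sum of the matrix traces on the factors. The bilinear form $\tau(xy)$ is nondegenerate.

Now let $F$ be the field generated by the roots of unity of order at most $k$. Then $[F:\mathbb F_p]\le k!$ and $\tau(T_{r+1})\subseteq F$. Choose a basis of $\bar A$ inside $T_r$. Inverting its Gram matrix shows that every element of $T_{r+1}$ has coordinates in $F$. By $(*)$ in $\bar A$, so does every element of $T$.

Hence the $\mathbb F_p$-span of $T$ in $\bar A$ has dimension at most $n^2k!$. The maps $\tilde s$ extend the action of $H$ on $T$ to an $\mathbb F_p$-linear action on this span. So $H$ has a representation of bounded degree whose image contains a copy of $T$. Lemma 3.1 now bounds $|T|$. ∎

**Lemma 3.3.** If $G$ has no nonabelian free subgroup, then its prime quotients $P$ satisfy $e(P)=|P|^{o(1)}$ as $|P|\to\infty$.

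*Proof.* Suppose that $e(P)\ge|P|^\eta$ along a sequence with $|P|\to\infty$, where $\eta>0$. Write $T^k\le P\le\operatorname{Aut}(T)\wr\mathrm{Sym}(k)$ with $T$ simple. We use the standard bounds $e(\mathrm{Sym}(k))=2^{o(k)}$, $|\operatorname{Aut}T|\le|T|^2$ and $|\operatorname{Out}T|=|T|^{o(1)}$.

The inequality $|T|^{\eta k}\le e(P)\le e(\mathrm{Sym}(k))|T|^2$ bounds $k$, so $|T|\to\infty$. Next,
$$e(P)\le k!\,\bigl(|\operatorname{Out}T|\,e(T)\bigr)^k$$
gives $e(T)\ge|T|^{\eta-o(1)}$. This excludes alternating groups. A classical group of rank $r$ over $\mathbb F_q$ has $e(T)\le q^{O(r)}$ and $\log|T|\gg r^2\log q$. So $T$ is eventually of Lie type and of bounded rank.

By the description of automorphisms in [13, §2.5], such a $T$ has a $\sigma$-invariant embedding in $\mathrm{GL}_n(\overline{\mathbb F}_p)$, with $n$ bounded, for which $\langle\operatorname{Inn}T,\sigma\rangle$ has bounded index in $\operatorname{Aut}T$. The normalizer in $P$ of a simple factor of the socle has index $k$. Hence some subgroup $H$ of bounded index in $G$ has a homomorphism as in Lemma 3.2. There are only finitely many such $H$, so $|T|$ is bounded, a contradiction. ∎

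**Proof of Theorem B.** Assume that $G$ has no nonabelian free subgroup. We claim that only finitely many normal subgroups of $G$ have prime quotient.

Otherwise $e(P)$ is unbounded on prime quotients, by (F5). So there are arbitrarily large prime quotients $P$ such that $e=e(P)$ exceeds $e(P')$ for every prime quotient $P'$ of smaller order. Put $m=|P|$. By Lemma 3.3 and (F2), we have $e=m^{o(1)}$, and some $t\in G$ of length $m^{o(1)}$ has order $e$ in $P$.

List the normal closures of $t,t^2,\dots,t^{e-1}$, repeating entries so that the list has length $2^j<2e$. Replace consecutive pairs by their commutator subgroups until one subgroup $M$ remains. Then $M$ lies in each of these normal closures. Let $N$ be the term $M^{(\mathrm{dl}(m))}$ of its derived series. By Lemma 2.1, $N$ has weight at most
$$6^{\,j+\mathrm{dl}(m)}(e|t|+2)=m^{o(1)}.$$

Every listed subgroup has nontrivial image in the prime group $P$, so $N\ne1$. On the other hand, a prime quotient of order less than $m$ kills one of $t,\dots,t^{e-1}$, and hence kills $M$. So $M$ has solvable image in every quotient of order less than $m$. By (F1), $N$ dies in all these quotients. For large $m$ this contradicts Lemma 2.1(c), proving the claim.

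Let $R$ be the intersection of the kernels of all prime quotients, with $R=G$ if there are none. It has finite index, so it is finitely generated and has finite weight. Its image in every finite quotient is solvable. Thus $R^{(\mathrm{dl}(m))}$ dies in every quotient of order at most $m$, and it has weight at most $(\log m)^{O(1)}$. By Lemma 2.1(c), it is trivial for large $m$. ∎

## 4. Proof of Theorem A

For a quotient ring $D$ of $\mathbb Z[X^{\pm1}]$, let $D\rtimes\mathbb Z$ be the group in which the generator of $\mathbb Z$ acts as multiplication by $X$. The case $D=\mathbb Z[X^{\pm1}]$ gives $W$. A polynomial of degree less than $N$ with bounded coefficients has word length $O(N)$.

In a quotient of $D\rtimes\mathbb Z$ of order at most $m$, the image of $D$ is $D/I$ for an ideal $I$. Let $k$ be the multiplicative order of $X$ in $D/I$. Since $D/I$ centralizes itself, $k$ divides its index in the quotient. Therefore
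$$k\le|D/I|,\qquad k\,|D/I|\le m. \tag{1}$$

### The lower bound for $W$

By (1), $k\le\sqrt m$. Consider the $2^N$ polynomials of degree less than $N$ with coefficients in $\{0,1\}$. Their residues modulo $X^k-1$ take at most $(N+1)^k$ values. Their joint residues for all $k\le\sqrt m$ therefore take at most $(N+1)^m$ values.

For some $N=O(m\log m)$, two of the polynomials have the same joint residues. Their difference is a nontrivial element of length $O(m\log m)$ that dies in every quotient of order at most $m$. Hence $n/\log n\preceq\mathrm{RF}_W$.

### The upper bound for $W$

Let $K$ be a large integer and $J=\lceil3\ln K\rceil$. For $K<k\le2K$, let $r(k)$ count the primes $jk+1$ with $1\le j\le J$. Put $\mathcal K=\{k:r(k)\ge2\}$. Writing $\phi$ for Euler's function, we claim that
$$\sum_{k\in\mathcal K}\phi(k)\gg K^2. \tag{2}$$

By the Siegel–Walfisz theorem, each $j\le J$ contributes $(1+o(1))jK/(\phi(j)\ln K)$ to $\sum_k r(k)$, uniformly in $j$. So $\sum_kr(k)\ge2K$, and hence $\sum_{k\in\mathcal K}r(k)\ge K$.

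For $j\ne j'$, put $b=jj'|j-j'|$. By the upper bound sieve [14, Chapter 2], the number of $k\le2K$ for which $jk+1$ and $j'k+1$ are both prime is
$$\ll (b/\phi(b))^2\,K/(\ln K)^2 .$$
The function $u/\phi(u)$ is submultiplicative, and $\sum_{u\le J}(u/\phi(u))^6\ll J$. By Hölder's inequality, the factors $(b/\phi(b))^2$ sum to $O(J^2)$. Thus
$$\sum_{k\in\mathcal K}r(k)^2\le2\sum_kr(k)(r(k)-1)\ll K.$$
Cauchy–Schwarz gives $|\mathcal K|\gg K$. Since $\sum_{K<k\le2K}1/\phi(k)\ll1$, a second application gives (2).

Now take a nontrivial element of length at most $n$ in the standard generators of $W$. If it has nonzero image in $\mathbb Z$, it survives in $\mathbb Z/(n+1)$. Otherwise it is conjugate to a nonzero polynomial $f$ of degree at most $n$ whose coefficients have absolute sum at most $n$.

Take $K=\lceil C\sqrt n\rceil$, with $C\ge1$ so large that the sum in (2) exceeds $n$. For some $k\in\mathcal K$, the $k$-th cyclotomic polynomial does not divide $f$. The remainder of $f$ modulo $X^k-1$ is then nonzero, and its coefficients have absolute value at most $n$.

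There are distinct primes $p,p'\equiv1\pmod k$, both at most $Jk+1$. Since $pp'>n$, the remainder is nonzero modulo one of them, say $p$. The polynomial $X^k-1$ has $k$ distinct roots in $\mathbb F_p$, so $f(\omega)\neq0$ for one such root $\omega$. Evaluation at $\omega$ detects $f$ in a group $\mathbb F_p\rtimes\mathbb Z/k$, of order $pk=O(n\log n)$. This proves Theorem A(1).

### Reduction to $W$

**Lemma 4.1.** Suppose that $D=\mathbb Z[X^{\pm1}]/\mathfrak p$ is a domain in which the image $\lambda$ of $X$ has infinite order. Then $\mathrm{RF}_W\preceq\mathrm{RF}_{D\rtimes\mathbb Z}$.

*Proof.* We may assume $\mathfrak p\neq0$. Since $\mathrm{RF}_W\preceq n\log n$, it suffices to find a nonzero element of $D$ of length $O(m^{2/3}\log m)$ that dies in all quotients of order at most $m$. By (1), each corresponding ideal $I$ either contains $\lambda^k-1$ for some $k\le m^{1/3}$, or has index at most $m^{2/3}$.

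In characteristic $p$ we have $D=\mathbb F_p[X^{\pm1}]$, a case also treated in [3]. Multiply all $X^k-1$ with $k\le m^{1/3}$ and all monic polynomials $g$ with $p^{\deg g}\le m^{2/3}$. The product lies in every $I$ and has degree $O(m^{2/3}\log m)$.

In characteristic zero, $\lambda$ is algebraic, of degree $b$ say. Choose a positive integer $c$ such that $c\lambda$ is an algebraic integer. The absolute norm $u_k$ of the algebraic integer $c^k(\lambda^k-1)$ is a positive integer of size $2^{O(k)}$ lying in $(\lambda^k-1)D$. Thus
$$u=\lfloor m^{2/3}\rfloor!\prod_{k\le m^{1/3}}u_k$$
lies in every $I$. As $D$ is torsion-free of rank $b$, we have $\log|D/uD|\le b\log u=O(m^{2/3}\log m)$.

By Kronecker's theorem, $|\lambda|>1$ for some absolute value on $\mathbb Q(\lambda)$, possibly non-archimedean. Fix $j$ with $|\lambda^j|>2$. The $2^N$ sums $\sum_{0\le i<N}\varepsilon_i\lambda^{ji}$ with $\varepsilon_i\in\{0,1\}$ are distinct. For some $N=O(m^{2/3}\log m)$, two of them are congruent modulo $u$. Their difference is the required element. ∎

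**Lemma 4.2.** Suppose that $A\trianglelefteq G$ is abelian and $G/A$ is virtually nilpotent. Then $G$ is virtually nilpotent or contains a group $D\rtimes\mathbb Z$ as in Lemma 4.1.

*Proof.* Pass to a subgroup of finite index so that $G/A$ is nilpotent. Each $t\in G$ makes $A$ a $\mathbb Z[X^{\pm1}]$-module by conjugation.

Suppose that, for some $t$ and some $a\in A$, a minimal prime $\mathfrak p$ over $\operatorname{Ann}(a)$ contains no $X^k-1$ with $k\ge1$. Minimal primes are associated, so $\mathfrak p=\operatorname{Ann}(a')$ for some $a'\in A$. Then $\langle a',t\rangle$ is the required subgroup.

Otherwise, for every $t$, each $a\in A$ is killed by some $(X^k-1)^c$. In particular, the $\langle t\rangle$-conjugates of a finitely generated subgroup of $A$ generate a finitely generated group. The group $G/A$ is finitely presented, so $A$ is the normal closure of a finite set. Also $G/A$ is a product of finitely many cyclic subgroups. Treating these one at a time shows that $A$ is finitely generated.

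The solvable group $G$ acts on $A\otimes\mathbb C$, and all eigenvalues are roots of unity. A subgroup of finite index acts triangularly, and its diagonal characters have finite image because it is finitely generated. So some subgroup of finite index containing $A$ acts unitriangularly on $A\otimes\mathbb C$ and trivially on the torsion subgroup of $A$. This subgroup is nilpotent. ∎

**Proof of Theorem A(2).** Suppose that $G$ is not virtually nilpotent. If $G$ contains a nonabelian free group, use (F4) and part 1. Otherwise, by Theorem B, we may pass to a subgroup of finite index and assume that $G$ is solvable. We induct on the derived length; the abelian case is vacuous.

Let $A$ be the last nontrivial term of the derived series, and put $C_1=C_G(A)$. By Lemma 2.1, $A$ has finite weight and $\mathrm{RF}_{G/C_1}\preceq\mathrm{RF}_G$. Since $A\le C_1$, the group $G/C_1$ has smaller derived length. So we are done by induction unless $G/C_1$ is virtually nilpotent.

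In that case $G/C_1$ is finitely presented. Hence $C_1$ is the normal closure of a finite set and has finite weight. Put $C_2=C_G(C_1)$. Again $A\le C_2$ and $\mathrm{RF}_{G/C_2}\preceq\mathrm{RF}_G$. So we are done unless $G/C_2$ is also virtually nilpotent.

In the remaining case, $C_1\cap C_2=Z(C_1)$ is abelian and $G/(C_1\cap C_2)$ is virtually nilpotent. Lemmas 4.2 and 4.1 finish the proof. ∎

**Proof of Theorem A(3).** If $\mathrm{RF}_G(n)=o(n/\log n)$, then $G$ is virtually nilpotent by parts 1 and 2. Virtual nilpotence gives $\mathrm{RF}_G\approx\log^\delta$ by [10, Theorem A]. The remaining implication is immediate. ∎

## 5. Proof of Theorem C

Lemma 2.1(c) and (d) need a bound on $\mathrm{RF}_G$ at all scales. A single scale calls for a different argument.

**Lemma 5.1.** Let $m\ge2$ and $\nu=6m^6$. There are distinct $\varepsilon,\varepsilon'\in\{0,1\}^\nu$ such that
$$\prod_{i=1}^{\nu}(a^{t^i})^{\varepsilon_i}=\prod_{i=1}^{\nu}(a^{t^i})^{\varepsilon'_i} \tag{3}$$
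whenever $a,t$ lie in a group of order at most $m$ and $a$ lies in a nilpotent normal subgroup.

*Proof.* We may assume that the group is $Q=\langle a,t\rangle$. It is solvable, and $a$ centralizes every chief factor. Choose a chief series $Q=Q_0>\dots>Q_c=1$. Each factor $Q_{i-1}/Q_i$ has the form $\mathbb F_{p_i}[X]/(g_i)$, with $g_i$ monic irreducible and $t$ acting as $X$. Let $q_i$ be its order.

Call a sequence of pairs $(p_i,g_i)$ with $\prod q_i\le m$ a *type*. At most $q$ pairs give a factor of order $q$. Since $(m/\prod q_i)^3\ge1$, the number of types is at most
$$m^3\sum_{c\ge0}\Big(\sum_{q\ge2}q^{-2}\Big)^c\le3m^3 .$$

Fix a type. In the free group $F$ on $a,t$, put $Y_0=\{a,t\}$. Write $g_i=\sum_{k=0}^jb_kX^k$ with integers $b_k$ and $b_j=1$. Let $Y_i$ consist of the following words, for all $y\in Y_{i-1}$:
$$y^{p_i},\qquad [y,y^{t^k}]\ \ (0<k<j),\qquad [y^{t^k},a]\ \ (0\le k<j),\qquad \prod_{k=0}^j(y^{t^k})^{b_k}.$$
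Then $|Y_i|\le(2j+1)|Y_{i-1}|\le q_i^2|Y_{i-1}|$, so $|Y_i|\le2m^2$.

Let $N_i$ be the normal closure of $Y_i$. By induction, $N_i$ maps into $Q_i$ for every $Q$ of this type. For $y\in Y_{i-1}$, the elements $y,y^t,\dots,y^{t^{j-1}}$ generate an abelian subgroup of $F/N_i$ of order at most $q_i$. This subgroup is centralized by $a$ and conjugated into itself by $t$, so it is normal. Therefore $[N_{i-1}:N_i]\le q_i^{2m^2}$ and $[F:N_c]\le m^{2m^2}$.

The intersection of the subgroups $N_c$ over all types has index at most $m^{6m^5}<2^\nu$. Hence two of the $2^\nu$ products in (3) agree modulo this intersection. ∎

**Proposition 5.2.** There is an absolute integer $C$ with the following property. If $S$ consists of $d$ elements and their inverses, and $\mathrm{RF}_G(m^{Cd})\le m$ for one integer $m\ge2$, then $G$ is virtually polycyclic.

*Proof.* Call a quantity *small* if it is at most $m^{O(d)}$, with an absolute implied constant. The constant $C$ is chosen in Step 4.

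Let $K_1,\dots,K_J$ be the distinct normal subgroups of $G$ whose quotient has order at most $m$ and has a faithful primitive action. By (F3), $J$ is small, since there are at most $m^d$ homomorphisms onto any given group of order at most $m$. Every prime quotient of order at most $m$ occurs here: its socle is not in its Frattini subgroup, so it has a core-free maximal subgroup.

Put $\Phi=\bigcap_iK_i$. Then $|G/\Phi|\le2^E$ for a small positive integer $E$. In every quotient of order at most $m$, the image of $\Phi$ lies in the Frattini subgroup and is therefore nilpotent.

**Step 1: a normal series from $G$ to $\Phi$.** Put $M_0=G$. For even $v$, put
$$M_{v+1}=\bigcap_i[M_v,M_v]K_i.$$
For odd $v$, let $I_v$ be the set of $j$ such that $G/K_j$ is prime with socle $M_vK_j/K_j$, and put
$$M_{v+1}=M_v\cap\bigcap_{j\in I_v}K_j .$$
By induction, $M_v=\bigcap_iM_vK_i$ and $M_v\ge M_{v+1}\ge\Phi$.

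Let $v$ be even, and suppose that the image $U$ of $M_v$ in $G/K_i$ is nontrivial. The image of $M_{v+1}$ is $[U,U]$. If this equals $U$, then $G/K_i$ has a nonabelian chief factor $U/V$. The associated prime quotient is $G/K_j$ for some $j\in I_{v+1}$, so $M_{v+2}$ centralizes $U/V$. In either case the image of $M_{v+2}$ is a proper subgroup of $U$. Hence $M_h=\Phi$ for $h=2\lfloor\log m\rfloor$.

**Step 2: short transversals.** We claim that there is a small $\Delta\ge E$ such that, for odd $v$, every coset of $M_{v+1}$ in $M_v$ meets $B(\Delta)$.

Fix $j\in I_v$. Consider the normal subgroups $M_vK_i$ for $1\le i\le J$, and $K_i$ for $i\in I_v\setminus\{j\}$. None of them lies in $K_j$. For the first kind this holds because $M_v\not\le K_j$. For the second kind, if $K_i<K_j$, then $K_j/K_i$ contains the socle of $G/K_i$, which again forces $M_v\le K_j$.

Each of these subgroups has index at most $m$. By Schreier's lemma, each contains an element of $B(2m)\setminus K_j$. Since $G/K_j$ is prime, for any $x,y\notin K_j$ there is $g\in B(m)$ with $[x,y^g]\notin K_j$.

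Combine the chosen elements in pairs in this way, repeating entries if necessary. There are at most $\lceil\log(2J)\rceil$ rounds, and each multiplies the length bound by at most $6$. We obtain an element $z_j\notin K_j$ of small length lying in all the listed subgroups. Thus $z_j\in M_v$, and $z_j\in K_i$ for $i\in I_v\setminus\{j\}$.

Every element of the socle of $G/K_j$ is the image of a product of at most $m$ conjugates of $z_j$ by elements of $B(m)$. The group $M_v/M_{v+1}$ embeds in the product of these socles. Multiplying over $j\in I_v$ proves the claim.

**Step 3: cubes.** Let $M\trianglelefteq G$ and $\ell\ge E$. We claim that there is $Y\subseteq M\cap B(3\ell)$ with $|Y|\le E$ such that, for all $g\in G$,
$$M\cap B(\ell)\subseteq\langle Y,\ \Phi\cap B(9E\ell)\rangle,\qquad Y^g\subseteq\langle Y,\ \Phi\cap B(9E\ell+2|g|)\rangle. \tag{4}$$

Choose $y_1,y_2,\dots$ for as long as possible, subject to two rules:

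- each $y_i$ lies in $M\cap B(\ell)$, or is the conjugate of an earlier term by an element of $S$;
- the products $y_1^{\varepsilon_1}\cdots y_i^{\varepsilon_i}$, with exponents in $\{0,1\}$, are distinct modulo $\Phi$.

The process stops with a set $Y$ of at most $E$ elements. Every element permitted by the first rule has length at most $\ell+2E\le3\ell$. By maximality, each such element $y$ satisfies $cy\equiv c'\pmod\Phi$ for two of the products $c,c'$. So $y=c^{-1}c'u$ with $u\in\Phi$ and $|u|\le(2E+1)3\ell\le9E\ell$. This gives the first inclusion in (4), and the second follows by induction on $|g|$.

**Step 4: relations in $G$.** With $\nu$ as in Lemma 5.1, put
$$\ell_v=36^v\Delta,\qquad L_v=6(v+1)E\nu\ell_h\qquad(0\le v\le h).$$
These numbers are small, since $h\le2\log m$. The following elements have small length and die in every quotient of order at most $m$:

- left-normed commutators of $\lfloor\log m\rfloor+1$ elements of $\Phi\cap B(L_h)$;
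- the quotient of the two sides of (3), for $a\in\Phi\cap B(L_h)$ and $t\in B(L_h)$.

Choose $C$ so that all these lengths are at most $m^{Cd}$. By hypothesis, all these elements are trivial in $G$. The first family shows that $\langle\Phi\cap B(L_h)\rangle$ is nilpotent.

For the second family, write $a_i=a^{t^i}$, and let $\alpha\le\beta$ be the first and last places where $\varepsilon$ and $\varepsilon'$ differ. Cancelling in (3) gives $a_\beta\in\langle a_\alpha,\dots,a_{\beta-1}\rangle$ and $a_\alpha\in\langle a_{\alpha+1},\dots,a_\beta\rangle$. Conjugating these relations by powers of $t$ shows that
$$t\text{ normalizes }\langle a^{t^k}:0\le k\le\nu\rangle\qquad\text{for } a\in\Phi\cap B(L_h),\ t\in B(L_h). \tag{5}$$

**Step 5: induction along the series.** Put
$$\Gamma_v=\langle M_v\cap B(\ell_v),\ \Phi\cap B(L_v)\rangle .$$
Then $\Gamma_0=G$, and $\Gamma_h$ is finitely generated nilpotent. We show that $\Gamma_v$ is virtually polycyclic if $\Gamma_{v+1}$ is. Recall that this class is closed under subgroups and extensions.

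Let $v$ be odd. By Step 2, $\Gamma_v$ contains a transversal $Z\subseteq B(\Delta)$ of $M_{v+1}$ in $M_v$, with $1\in Z$. The subgroup $\Gamma_v\cap M_{v+1}$ has finite index in $\Gamma_v$. It has Schreier generators $zxz'^{-1}$, where $z,z'\in Z$ and $x$ is one of the given generators of $\Gamma_v$. If $x\in\Phi$, then $z'=z$. So each Schreier generator lies in $M_{v+1}\cap B(\ell_v+2\Delta)$ or in $\Phi\cap B(L_v+2\Delta)$. Hence $\Gamma_v\cap M_{v+1}\le\Gamma_{v+1}$, as required.

Let $v$ be even, so that $M_v/M_{v+1}$ is abelian. Apply Step 3 to $(M_v,\ell_v)$ to obtain $t_1,\dots,t_r\in M_v\cap B(3\ell_v)$ with $r\le E$. Apply it to $(M_{v+1},12\ell_v)$ to obtain $Y\subseteq M_{v+1}\cap B(\ell_{v+1})$. Define
$$U_0=\Phi\cap B(L_v),\qquad U_i=\{u^{t_i^k}:u\in U_{i-1},\ 0\le k\le\nu\},$$
$$H_i=\langle t_{i+1},\dots,t_r,\ Y,\ U_i\rangle .$$
Elements of $U_r$ have length at most $L_v+6E\nu\ell_v\le L_{v+1}$, so $H_r\le\Gamma_{v+1}$. By (4), $\Gamma_v\le H_0$.

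We check that $t_i$ normalizes $H_i$. It normalizes $\langle U_i\rangle$ by (5). The commutators $[t_j,t_i^{\pm1}]$ lie in $M_{v+1}\cap B(12\ell_v)$. Since $108E\ell_v+6\ell_v\le L_v$, (4) shows that these commutators and the sets $Y^{t_i^{\pm1}}$ all lie in $\langle Y,U_0\rangle\le H_i$.

Thus $H_{i-1}$ is a subgroup of $H_i\langle t_i\rangle$, in which $H_i$ is normal with cyclic quotient. Descending from $i=r$ shows that $H_0$, and hence $\Gamma_v$, is virtually polycyclic. ∎

**Proof of Theorem C.** If $G$ is not virtually polycyclic, Proposition 5.2 gives $\mathrm{RF}_G(m^{Cd})>m$ for every $m\ge2$. Hence $n^{1/(Cd)}\preceq\mathrm{RF}_G$. If $G$ is virtually polycyclic but not virtually nilpotent, then $n\preceq\mathrm{RF}_G$ by [9, Theorem C]. ∎

## References

1. L. Babai, E. Szemerédi, *On the complexity of matrix group problems I*, Proc. 25th FOCS (1984).
2. K. Bou-Rabee, *Quantifying residual finiteness*, J. Algebra 323 (2010).
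3. K. Bou-Rabee, J. Chen, A. Timashova, *Residual finiteness growths of lamplighter groups*, arXiv:1909.03535.
4. K. Bou-Rabee, D. B. McReynolds, *Asymptotic growth and least common multiples in groups*, Bull. Lond. Math. Soc. 43 (2011).
5. K. Bou-Rabee, D. B. McReynolds, *Extremal behavior of divisibility functions*, Geom. Dedicata 175 (2015).
6. H. Bradford et al., *GAGTA 2023 Problem Session*, §1, arXiv:2310.04207 (related open questions on slow residual finiteness growth).
7. H. Bradford, A. Thom, *Short laws for finite groups and residual finiteness growth*, Trans. Amer. Math. Soc. 371 (2019).
8. J. Deré, J. Matthys, *Residual finiteness growth in two-step nilpotent groups*, arXiv:2505.21090.
9. J. Deré, J. Matthys, *Residual finiteness growth in minimax groups*, arXiv:2510.21387.
10. J. Deré, J. Matthys, L. Vandeputte, *Residual finiteness growth in virtually nilpotent groups*, arXiv:2512.16585.
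11. S. Eberhard, E. Maini, L. Sabatini, G. Tracey, *Diameter bounds for arbitrary finite groups and applications*, arXiv:2604.15303.
12. S. P. Glasby, *The composition and derived lengths of a soluble group*, J. Algebra 120 (1989).
13. D. Gorenstein, R. Lyons, R. Solomon, *The Classification of the Finite Simple Groups, Number 3*, Amer. Math. Soc., 1998.
14. H. Halberstam, H.-E. Richert, *Sieve Methods*, Academic Press, 1974.
15. A. Jaikin-Zapirain, L. Pyber, *Random generation of finite and profinite groups and group enumeration*, Ann. of Math. 173 (2011).
16. A. Lubotzky, *Enumerating boundedly generated finite groups*, J. Algebra 238 (2001).
17. J. Milnor, *Growth of finitely generated solvable groups*, J. Differential Geom. 2 (1968).
18. J. Tits, *Free subgroups in linear groups*, J. Algebra 20 (1972).
19. E. I. Zelmanov, *Solution of the restricted Burnside problem for groups of odd exponent*, Izv. Akad. Nauk SSSR Ser. Mat. 54 (1990); and *Solution of the restricted Burnside problem for 2-groups*, Mat. Sb. 182 (1991).
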